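\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pe}{\mathcal P}
\newcommand{\E}{\mathcal E}
\newcommand{\Po}{\mathcal P^\circ}
\newcommand{\Eo}{\mathcal E^\circ}
\newcommand{\EE}{\mathbb E}
\newcommand{\C}{\mathcal C}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Hp}{\mathcal H_{\rm pot}}
\newcommand{\Hd}{\mathcal H_{\rm sol}}
\newcommand{\Ls}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Vor}{\operatorname{Vor}}
\newcommand{\Cen}{\operatorname{Cen}}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\parb}[1]{\medskip\noindent{\bf #1}\quad}
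\newcommand{\pari}[1]{\medskip\noindent{\it #1}\quad}

\title{Harmonic deformation of Delaunay triangulations\\ under a second moment condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Delaunay graph of an ergodic point process in any dimension and assume only a second moment for the edge lengths. We prove that the zero-temperature harness process converges, that there is at most one harmonic surface with a given tilt, and that the random walk satisfies a quenched invariance principle. Every tilt is attained exactly when the diffusion matrix is nondegenerate. The proof of the invariance principle also shows that the Kipnis--Varadhan central limit theorem holds from almost every starting point.
\end{abstract}

\section{Introduction}

Let $S$ be a stationary ergodic point process in $\R^d$, and join two of its points when their Voronoi cells share a face of dimension $d-1$. A \emph{harmonic deformation} of the resulting Delaunay graph is a map $H:S\to\R^d$ that puts every vertex at the mean position of its neighbors and looks like the identity on large scales. Ferrari, Grisi and Groisman \cite{FGG} obtained the coordinates of $H$ as limits of the zero-temperature harness process of Hammersley \cite{Ham}, which replaces heights by local averages at random times. They assume mixing, aperiodicity, general position, an exponential moment for the degree, a second moment for the surface area of a cell, and more than four moments for the edge lengths and the initial gradient. They prove uniqueness for $d\le2$, and they leave open the invariance principle for the random walk when $d\ge3$.

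Our only assumption, besides ergodicity, is that hyperplanes have finite energy. In every dimension we prove convergence of the harness process from any initial surface of finite energy, uniqueness of the harmonic surface with a given tilt, and the quenched invariance principle. We also find the necessary and sufficient condition for existence with every tilt. It holds under the assumptions of \cite{FGG} and for every planar process in general position, and it can fail when $d\ge 3$.

The usual route to a quenched invariance principle is a uniform sublinear bound on the \emph{corrector} $H(s)-s$, obtained from heat kernel estimates or elliptic regularity. We prove instead a maximal inequality that is valid for every reversible jump process. After a time change that makes the local variance bounded, the regularized corrector satisfies a fourth moment estimate whose right side is summable over dyadic scales. This allows us to compare the local variance of the corrected walk with that of the original walk, at all scales at once. Since no geometry is involved, the argument also answers a question of Kipnis and Varadhan \cite{KV}, and it gives the quenched invariance principle for ergodic conductances of finite mean on $\Z^d$.

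\section{Preliminaries and main result}

\parb{Point processes and harmonic surfaces}
Throughout, $S$ is a simple, stationary and ergodic point process in $\R^d$, $d\ge1$, with intensity $1$. We write $\Pe,\E$ for its law and expectation, $\Po,\Eo$ for their Palm versions, and $\tau_xS=S-x$. Let $\Vor(s)$ be the Voronoi cell of $s\in S$, and let $\Cen(x)$ be the point of $S$ closest to $x\in\R^d$, ties being broken lexicographically. We write $s\sim s'$ if $\Vor(s)\cap\Vor(s')$ has dimension $d-1$. In that case $b(s,s')$ is the $(d-1)$-dimensional measure of this face (equal to $1$ if $d=1$), and $\ell(s,s')=|s'-s|$. The degree of $s$ is $a(s)$. Almost surely the cells are bounded polytopes and the graph is locally finite and connected \cite[Section 10.2]{SW}.

Our terminology follows \cite{FGG}. A \emph{surface} is a measurable real function $\eta(s)=\eta(s,S)$ of a point $s\in S$, and a \emph{field} is a measurable real function $\zeta(s,s')=\zeta(s,s',S)$ of a pair of neighbors. A surface is \emph{translation invariant}, and a field is \emph{covariant}, if its value does not change when all its arguments are translated together. A \emph{flux} is an antisymmetric field. We put
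\[
\nabla\eta(s,s')=\eta(s')-\eta(s),\qquad \Div\zeta(s)=\sum_{s'\sim s}\zeta(s,s'),\qquad \Delta=\Div\nabla,
\]
and call $\eta$ \emph{harmonic} if $\Delta\eta=0$ almost surely. For a covariant field let
\[
\C(\zeta)=\frac12\,\Eo\sum_{s\sim0}\zeta(0,s).
\]
The covariant fluxes with $\C(\zeta^2)<\infty$ form a Hilbert space $\Hs$, and those with zero divergence form a closed subspace $\Hd$. If $\nabla\gamma\in\Hs$, the orthogonal projection of $\nabla\gamma$ on $\Hd$ is the gradient of a harmonic surface (Lemma \ref{decomp}). We call this surface $\Pi\gamma$, and normalize it to vanish at the origin under $\Po$.

\parb{Tilt}
For a surface $\eta$ with covariant gradient put $\hat\eta(x)=\eta(\Cen(x))-\eta(\Cen(0))$. We say that $\eta$ has \emph{tilt} $c\in\R^d$ if, for every $x\in\R^d$,
\begin{equation}\label{tilt}
\hat\eta(Kx)/K\longrightarrow c\cdot x\qquad\text{in $\Pe$-probability as }K\to\infty .
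\end{equation}
The hyperplane $\gamma_c(s)=c\cdot s$ has tilt $c$. In \cite{FGG} the tilt is defined by almost sure limits along lines parallel to the axes. That definition implies \eqref{tilt}, and under the assumptions of \cite{FGG} the almost sure limits can be recovered from \eqref{tilt}; see Lemma \ref{lines}.

\parb{Harness process}
Each point carries an independent Poisson clock of rate $1$. When the clock at $s$ rings, the height $\eta(s)$ is replaced by $a(s)^{-1}\sum_{s'\sim s}\eta(s')$. We denote by $\eta_t$ the surface at time $t$; the construction is recalled in Section \ref{harness}. For fields that depend on the clocks, $\C$ includes the average over the clocks.

\parb{Assumptions}
Our standing assumption is
\begin{equation}\tag{M}\label{M}
\Eo\sum_{s\sim0}|s|^2<\infty ,
\end{equation}
which says exactly that $\nabla\gamma_c\in\Hs$ for all $c$. We do not assume that the mean degree is finite. Define
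\[
h_c=\Pi\gamma_c,\qquad H=(h_{e_1},\dots,h_{e_d}),\qquad D_{ij}=\C(\nabla h_{e_i}\nabla h_{e_j}).
\]
The following condition appears only as a sufficient criterion:
\begin{equation}\tag{F}\label{F}
\Eo\sum_{s\sim0}b(0,s)^2<\infty .
\end{equation}
Assumptions A3 and A5 of \cite{FGG} imply \eqref{M}, and A4 implies \eqref{F}. Other sufficient conditions for \eqref{M} can be found in \cite{FT}. Finally, $Y_t$ is the random walk on $S$ that starts at the origin and crosses each incident edge at rate $1$.

\begin{Theorem}\label{main}
Let $d\ge1$ and assume \eqref{M}.
\begin{itemize}
\item[\rm(a)] If $D$ is positive definite, then $h_c$ has tilt $c$ for every $c\in\R^d$, and every surface with gradient in $\Hs$ has a tilt. The matrix $D$ is positive definite if \eqref{F} holds, and also if $d=2$ and almost surely no four points of $S$ lie on a circle.
\item[\rm(b)] If $\nabla\gamma\in\Hs$ and $\eta_t$ is the harness process started from $\gamma$, then
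\[
\lim_{t\to\infty}\C\big(|\nabla\eta_t-\nabla\Pi\gamma|^2\big)=0 .
\]
If $\gamma$ has tilt $c$, then $\Pi\gamma=h_c$.
\item[\rm(c)] Let $g$ be a harmonic surface with covariant gradient and tilt $c$, such that $\C(\ell\,|\nabla g|)<\infty$; this last condition holds whenever $\nabla g\in\Hs$. Then $g-g(0)=h_c$. If $c\ne0$ and $Dc=0$, there is no such surface.
\item[\rm(d)] For $\Po$-almost every $S$ the walk does not explode and, under its law given $S$,
\[
T^{-1/2}\sup_{t\le T}|H(Y_t)-Y_t|\longrightarrow0\qquad\text{in probability as }T\to\infty.
\]
Under the same law, $(T^{-1/2}Y_{Tt})_{t\ge0}$ converges in the Skorokhod topology to a Brownian motion with covariance matrix $2D$.
\end{itemize}
\end{Theorem}

Items (a)--(c) extend the corresponding items of \cite[Theorem 2.1]{FGG}. The convergence in (b) is in the norm of $\Hs$, which is the convergence established in \cite[Section 6]{FGG}. It implies that $\eta_t(s)-\eta_t(0)\to\Pi\gamma(s)$ in probability for any measurable choice of a point $s\in S$. By (a) and (c), nondegeneracy of $D$ is necessary and sufficient for the existence of a harmonic deformation of finite energy. Section \ref{example} shows that it does not follow from \eqref{M} when $d\ge3$.

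\pari{Random walks in random graphs.}
Rousselle \cite{Rou} proved the quenched invariance principle on Delaunay triangulations for a class of isotropic processes that includes the Poisson process. His hypotheses include exponentially small void probabilities and a comparison of good boxes with highly supercritical independent percolation. For planar graphs see also Gwynne, Miller and Sheffield \cite{GMS}. Under second moment conditions, what was available in general dimension is convergence in probability with respect to the environment, by the method of \cite{KV,DFGW}, and homogenization of the generator \cite{Fag}.

For ergodic nearest-neighbor conductances $\omega$ on $\Z^d$, Biskup \cite{Bis} obtained the quenched result in $d=2$ when $\omega$ and $1/\omega$ are integrable. For $d\ge3$, Andres, Deuschel and Slowik \cite{ADS} require $\omega\in L^p$ and $1/\omega\in L^q$ with $1/p+1/q<2/d$, and Bella and Sch\"affner \cite{BeS} improved this to $1/p+1/q<2/(d-1)$. Our proof of (d) gives the following.

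\begin{Theorem}\label{rcm}
Let $\omega(x,y)=\omega(y,x)\ge0$ be stationary ergodic conductances on $\Z^d$, $d\ge1$, whose support is almost surely a connected graph on $\Z^d$. Assume $\EE\sum_x\omega(0,x)|x|^2<\infty$. For almost every $\omega$, the walk that starts at $0$ and jumps at rates $\omega(x,y)$ converges, under diffusive scaling, to a Brownian motion with deterministic covariance. The covariance is nondegenerate if $\EE[1/\omega(0,e_i)]<\infty$ for $i=1,\dots,d$.
\end{Theorem}

The moment cannot be lowered: Barlow, Burdzy and Tim\'ar \cite{BBT} give a counterexample in which $\omega$ and $1/\omega$ have all moments of order less than one.

\pari{Corrector.}
The description of the corrector as a projection is standard; see \cite{MP,BB}. In \cite{Rou,ADS,BeS} the corrector is shown to be sublinear uniformly in large boxes. On $\Z^d$ this stronger property can fail when $1/p+1/q>2/(d-1)$ \cite{BCKW}, which is why we estimate the corrector only along the walk.

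In the abstract setting, Kipnis and Varadhan \cite{KV} proved the central limit theorem for stationary reversible chains and asked whether it holds from almost every starting point. Derriennic and Lin \cite{DL} and Cuny and Peligrad \cite{CP} proved this under reinforced spectral conditions. We show that no reinforcement is needed; to our knowledge the question was open.

\begin{Theorem}\label{kv}
Let $(Z_n)$ be a Markov chain on a standard Borel space whose kernel $Q$ is reversible and ergodic for a probability $\mu$. Let $V\in L^2(\mu)$ have spectral measure $\rho$ with respect to $Q$, and assume
\[
\sigma^2:=\int_{[-1,1]}\frac{1+z}{1-z}\,\rho(dz)<\infty .
\]
For $\mu$-almost every $x$, when $Z_0=x$, the process $\big(n^{-1/2}\sum_{k<nt}V(Z_k)\big)_{t\ge0}$ converges in law to a Brownian motion with variance $\sigma^2$.
\end{Theorem}

\pari{Uniqueness.}
On $\Z^d$, uniqueness was proved by Biskup and Spohn \cite{BSp} for elliptic conductances, and Liouville theorems for degenerate coefficients with higher moments are given in \cite{BFO,Ng}. The entropy method of \cite{BDKY} treats harmonic functions that are uniformly sublinear, which is more than having zero tilt. Some integrability assumption in (c) is to be expected: for uniformly elliptic conductances in dimension $d\ge3$, Bou-Rabee \cite{BR} constructs nonconstant harmonic functions that are jointly stationary with the environment.

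\medskip
Section \ref{fields} collects facts about $\Hs$, and Section \ref{sectilt} relates the tilt to divergence-free fluxes and proves (a). Sections \ref{harness} and \ref{converge} deal with the harness process, and Section \ref{unique} with uniqueness. Section \ref{walk} contains the maximal inequality and the proofs of (d) and of Theorems \ref{rcm} and \ref{kv}. It does not depend on Sections \ref{sectilt}--\ref{unique}.

\section{Point processes, fields and gradients}\label{fields}

We use three standard identities of Palm theory \cite[Chapter 3]{SW}. They are the Campbell formula, the Voronoi inversion formula and the mass transport principle:
\begin{gather*}
\E\sum_{s\in S}f(s,\tau_sS)=\int\Eo f(x,S)\,dx,\qquad
\E f(S)=\Eo\int_{\Vor(0)}f(\tau_zS)\,dz,\\
\Eo\sum_{s\sim0}\zeta(0,s)=\Eo\sum_{s\sim0}\zeta(s,0).
\end{gather*}
Here $\zeta$ is covariant, and the summands and integrands are nonnegative or absolutely integrable. These identities need no aperiodicity, and they remain true in the presence of additional, jointly stationary, randomness. By the first one, a property that holds $\Po$-almost surely at the origin holds almost surely at every point.

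Let $\Ls$ be the space of translation invariant surfaces with $\Eo[a(0)\phi(0)^2]<\infty$. For $\phi\in\Ls$ and $\zeta\in\Hs$, mass transport gives
\begin{equation}\label{parts}
\C(|\nabla\phi|^2)\le2\,\Eo[a(0)\phi(0)^2],\qquad \C(\zeta\,\nabla\phi)=-\Eo[\phi(0)\Div\zeta(0)].
\end{equation}
Let $\Hp$ be the closure of $\nabla\Ls$ in $\Hs$. By truncation, the gradients of bounded elements of $\Ls$ are dense in $\Hp$.

\begin{Lemma}\label{decomp}
We have the orthogonal decomposition $\Hs=\Hp\oplus\Hd$, and every element of $\Hp$ is the gradient of a surface.
\end{Lemma}

\begin{proof}
By \eqref{parts}, $\Hd$ is orthogonal to $\Hp$. If $\zeta$ is orthogonal to $\Hp$, take $\phi=a^{-1}\Div\zeta$, which is in $\Ls$ by Cauchy--Schwarz. Then \eqref{parts} gives $\Div\zeta=0$. If $\nabla\phi_n\to\zeta$ in $\Hs$, a subsequence converges almost surely on the edges at the origin, and hence on all edges. So $\zeta$ sums to zero around every cycle, and it is a gradient.
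\end{proof}

In particular $\Pi\gamma$ is well defined, $\nabla(\gamma-\Pi\gamma)\in\Hp$, and
\begin{equation}\label{Dij}
D_{ij}=\C(\nabla h_{e_i}\nabla\gamma_{e_j}),\qquad c\cdot Dc=\C(|\nabla h_c|^2).
\end{equation}

\section{Tilt}\label{sectilt}

In \cite{FGG} the tilt is computed by pairing the gradient with one explicit divergence-free flux, which lies in $\Hs$ under \eqref{F}. We work with arbitrary divergence-free fluxes. Let $U$ be the open unit ball of $\R^d$ and, for a surface $\eta$ with covariant gradient, put
\[
p_K(x)=\E\big[1\wedge|\hat\eta(Kx)|/K\big].
\]
Since $\hat\eta(x+y)-\hat\eta(y)$ has the law of $\hat\eta(x)$, the function $p_K$ is even and subadditive.

\begin{Lemma}\label{measure}
{\rm(i)} If $\int_U\int_Up_K(x-y)\,dx\,dy\to0$, then $\eta$ has tilt $0$.

{\rm(ii)} If $\eta$ has tilt $0$, then $[\eta(\Cen(Kx))-\eta(0)]/K\to0$ in measure with respect to $dx\otimes\Po$, for $x$ in any bounded set.
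\end{Lemma}

\begin{proof}
(i) The hypothesis implies $\int_Up_K\to0$. For $|x|<1/2$, average the inequality $p_K(x)\le p_K(x-y)+p_K(y)$ over $|y|<1/2$ to get $p_K(x)\to0$. Subadditivity extends this to all $x$.

(ii) By the inversion formula,
\[
p_K(x)=\Eo\int_{\Vor(0)}1\wedge\frac{|\eta(\Cen(Kx+z))-\eta(0)|}K\,dz .
\]
Integrate over $|x|\le R+1$, keep only $z\in U$, and use $x+z/K$ as the new variable. For $K\ge1$ this gives
\[
\Eo\Big[\,|\Vor(0)\cap U|\int_{|x|\le R}1\wedge\frac{|\eta(\Cen(Kx))-\eta(0)|}K\,dx\Big]\le\int_{|x|\le R+1}p_K\longrightarrow0 .
\]
The volume $|\Vor(0)\cap U|$ is almost surely positive, so (ii) follows.
\end{proof}

\begin{Proposition}\label{orth}
Let $\eta$ have covariant gradient and tilt $0$. Let $J$ be a covariant flux with $\Div J=0$, $\C(\ell|J|)<\infty$ and $\C((J\nabla\eta)^-)<\infty$. Then $J\nabla\eta$ is integrable and $\C(J\nabla\eta)=0$.
\end{Proposition}

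\begin{proof}
Fix $\delta>0$ and a smooth compactly supported $f\ge0$ with $\int f=1$. Put $f_K(x)=f(x/K)$ and $A=\int|\operatorname{grad}f|$. Under $\Pe$, let $w(s)$ be $\eta(s)-\eta(\Cen(0))$ truncated at $\pm\delta K$. Then $\nabla w=\vartheta\nabla\eta$, where $0\le\vartheta\le1$, and $\vartheta=1$ on edges where neither endpoint is truncated.

The surface $f_Kw$ has finite support and $\Div J=0$, so the sum of $J\,\nabla(f_Kw)$ over ordered pairs of neighbors is zero. That is,
\begin{equation}\label{sumparts}
\sum_{s\sim s'}f_K(s)\,(\vartheta J\nabla\eta)(s,s')=-\sum_{s\sim s'}w(s')\,(J\nabla f_K)(s,s').
\end{equation}
By the Campbell formula, the expected absolute value of the right side is at most
\[
\delta K\,\Eo\sum_{s\sim0}|J(0,s)|\int|f_K(x+s)-f_K(x)|\,dx\le2\delta AK^d\,\C(\ell|J|).
\]
The negative terms on the left of \eqref{sumparts} have an integrable sum, so the Campbell formula applies there too. We obtain
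\[
\Big|\int f(x)\,\Eo\sum_{s\sim0}\vartheta_K(x,s)\,(J\nabla\eta)(0,s)\,dx\Big|\le2\delta A\,\C(\ell|J|),
\]
where $\vartheta_K(x,s)\in[0,1]$ equals $1$ as soon as $|\eta(0)-\eta(\Cen(-Kx))|+|\nabla\eta(0,s)|\le\delta K$. By Lemma \ref{measure}(ii), $\vartheta_K\to1$ almost everywhere along a subsequence. Fatou's lemma shows that $(J\nabla\eta)^+$ is integrable. Dominated convergence then gives $|\C(J\nabla\eta)|\le\delta A\,\C(\ell|J|)$, and $\delta$ is arbitrary.
\end{proof}

For the converse we need a deterministic fact, which is a version of Allard's constancy lemma \cite{All}.

\begin{Lemma}\label{constancy}
For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $V$ be a complex function on $2U$ with $|V|\le1$. Suppose that $\partial_iV=\Div r_i+q_i$ in the sense of distributions for $i=1,\dots,d$, where the vector fields $r_i$ and the functions $q_i$ are bounded and $\sum_i\int_{2U}(|r_i|+|q_i|)\le\delta$. Then $\int_U\int_U|V(x)-V(y)|\,dx\,dy\le\varepsilon$.
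\end{Lemma}

\begin{proof}
Consider a sequence of such functions with $\delta\to0$. Extend $r_i$ and $q_i$ by zero, let $G$ be the fundamental solution of the Euclidean Laplacian, and put
\[
W=\sum_{i,j}\partial_i\partial_jG*r_{ij}+\sum_i\partial_iG*q_i .
\]
Then $V-W$ is harmonic in $2U$. The Calder\'on--Zygmund weak $(1,1)$ inequality \cite[Chapter II]{St} and the local integrability of $\partial_iG$ show that $W\to0$ in measure on $2U$. Moreover, $W$ and $\partial_iV$ tend to zero as distributions on $2U$. By the mean value property, the harmonic functions $\partial_i(V-W)$ therefore tend to zero uniformly on $U$. Hence $V(x)-V(y)\to0$ in measure on $U\times U$, and bounded convergence finishes the proof.
\end{proof}

\begin{Proposition}\label{converse}
Suppose that $D$ is positive definite. If $\nabla\eta\in\Hs$ is orthogonal to $\nabla h_{e_1},\dots,\nabla h_{e_d}$, then $\eta$ has tilt $0$.
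\end{Proposition}

\begin{proof}
Let $J_i=\sum_j(D^{-1})_{ij}\nabla h_{e_j}$. By \eqref{Dij} and the hypothesis,
\begin{equation}\label{means}
\Div J_i=0,\qquad \C(J_i\nabla\gamma_{e_j})=\one\{i=j\},\qquad \C(J_i\nabla\eta)=0 .
\end{equation}
Let $\varrho_n$ be the convolution of a fixed smooth compactly supported probability density with the uniform density on $[-n,n]^d$. Fix $\theta\in\R$ and, under $\Pe$, put
\[
v(s)=\exp\big(\ii\theta[\eta(s)-\eta(\Cen(0))]/K\big).
\]
We spread the flux $vJ_i$ along the edges and smooth it:
\[
\Phi_i(x)=\frac12\sum_{s\sim s'}\frac{v(s)+v(s')}2\,J_i(s,s')\,(s'-s)\int_0^1\varrho_n\big(x-s-t(s'-s)\big)\,dt .
\]
Since $\C(\ell|J_i|)<\infty$, this is the convolution of $\varrho_n$ with a locally finite vector measure, so it is smooth. Antisymmetry and $\Div J_i=0$ show that its Euclidean divergence is
\[
\Div\Phi_i(x)=\frac12\sum_{s\sim s'}\varrho_n(x-s)\,(J_i\nabla v)(s,s').
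\]
Set $V(x)=v(\Cen(Kx))$, $r_i(x)=V(x)e_i-\Phi_i(Kx)$ and $q_i(x)=K(\Div\Phi_i)(Kx)$. Then $\partial_iV=\Div r_i+q_i$. The quotient $v(s)/v(\Cen(x))$ is unchanged when $s$, $x$ and $S$ are translated together. Therefore the laws of $|r_i(x)|$ and $|q_i(x)|$ do not depend on $x$.

Let $K\to\infty$ with $n$ fixed. By dominated convergence we have, in $L^1(\Pe)$,
\[
r_i(0)\to e_i-\Phi_i^0(0),\qquad q_i(0)\to\frac{\ii\theta}2\sum_{s\sim s'}\varrho_n(-s)\,(J_i\nabla\eta)(s,s'),
\]
where $\Phi_i^0$ is defined as $\Phi_i$ with $v\equiv1$. Both limits are averages over $[-n,n]^d$ of stationary integrable random fields, and these fields have mean zero by \eqref{means}. By the mean ergodic theorem both limits tend to zero in $L^1(\Pe)$ as $n\to\infty$. Thus
\[
\lim_{n\to\infty}\limsup_{K\to\infty}\ \E\int_{2U}(|r_i|+|q_i|)=0 .
\]
The function $V$ does not depend on $n$. Lemma \ref{constancy} and Markov's inequality give
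\[
\lim_{K\to\infty}\E\int_U\int_U\big|\exp\big(\ii\theta[\hat\eta(Kx)-\hat\eta(Ky)]/K\big)-1\big|\,dx\,dy=0 .
\]
This holds for every $\theta$. By L\'evy's continuity theorem, $[\hat\eta(Kx)-\hat\eta(Ky)]/K\to0$ in measure with respect to $dx\,dy\otimes\Pe$. Lemma \ref{measure}(i) now applies.
\end{proof}

\begin{proof}[{\bf Proof of (a) of Theorem \ref{main}}]
Suppose that $D$ is positive definite and $\nabla\gamma\in\Hs$. Let $c$ solve $(Dc)_i=\C(\nabla\gamma\,\nabla h_{e_i})$ for all $i$. By \eqref{Dij}, Proposition \ref{converse} applies to $\gamma-\gamma_c$, so $\gamma$ has tilt $c$. For $\gamma=h_{c'}$ the solution is $c=c'$.

To prove that $D$ is positive definite it suffices, by \eqref{Dij}, to find for each $c\ne0$ a flux $J\in\Hd$ with $\C(J\nabla\gamma_c)>0$. Under \eqref{F} we take the flux of \cite{FGG},
\[
J(s,s')=b(s,s')\,\frac{c\cdot(s'-s)}{|s'-s|}.
\]
It has zero divergence by the divergence theorem on $\Vor(s)$. The product $J\nabla\gamma_c$ is nonnegative, and it is positive on some edge at the origin because $\Vor(0)$ is bounded.

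Now let $d=2$, with no four points on a circle, so that the graph is a triangulation. Let $c^\perp$ be $c$ rotated by $\pi/2$. Put $J(s,s')=c^\perp\cdot(z_+-z_-)$, where $z_+$ and $z_-$ are the third vertices of the triangles to the left and to the right of the directed edge $(s,s')$. This is a covariant flux. If $s_1,\dots,s_k$ are the neighbors of $0$ in counterclockwise order, then $J(0,s_j)=c^\perp\cdot(s_{j+1}-s_{j-1})$, with indices modulo $k$. Hence $\Div J=0$, and $J\in\Hs$ by \eqref{M}. Finally,
\[
\sum_j(c\cdot s_j)\,J(0,s_j)=|c|^2\sum_j\det(s_j,s_{j+1})>0.\qedhere
\]
\end{proof}

We end the section by comparing \eqref{tilt} with almost sure limits along lines.

\begin{Lemma}\label{lines}
Let $\eta$ have covariant gradient. If $\hat\eta(Ke_i)/K\to c_i$ almost surely as $K\to\pm\infty$ for each $i$, then $\eta$ has tilt $c$. Conversely, assume \eqref{F}, and let $\nabla\eta\in\Hs$ and $\eta$ have tilt $c$. Then for each $x\in\R^d$ and each unit vector $u$, almost surely $\hat\eta(x+Ku)/K\to c\cdot u$ as $K\to\pm\infty$.
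\end{Lemma}

\begin{proof}
The first claim is the subadditivity of $p_K$ for the surface $\eta-\gamma_c$. For the second, note that by stationarity the line $x+\R u$ almost surely changes cell only through faces of dimension $d-1$. Let $A_k$ be the sum of $|\nabla\eta|$ over the faces crossed between $x+ku$ and $x+(k+1)u$. The sequence $(A_k)$ is stationary, and $\E A_0\le\C(b|\nabla\eta|)<\infty$ by the Campbell formula. Birkhoff's theorem gives almost sure limits along integer $K$, and $A_k/k\to0$ extends them to real $K$. They are identified by \eqref{tilt}.
\end{proof}

\section{The harness process}\label{harness}

We use the graphical construction of \cite[Section 5]{FGG}. Attach to the points independent Poisson processes $\T=(\T_s)$ of rate $1$, and write $\EE$ for the expectation over all the randomness, with $S$ distributed as $\Po$. Start a walk at $s$ at time $t$ and run it backwards in time. Whenever it meets an epoch of the clock at its current position, it moves to a uniformly chosen neighbor. Let $B^s_t$ be its position at time $0$, and define
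\begin{equation}\label{dual}
\eta_t(s)=\EE\big[\gamma(B^s_t)\,\big|\,S,\T\big].
\end{equation}

\begin{Lemma}\label{apriori}
If $\nabla\gamma\in\Hs$, then \eqref{dual} is well defined. The surface $\psi_t=\eta_t-\gamma$ is a translation invariant function of $(S,\T)$, and
\[
\EE[a(0)\psi_t(0)^2]\le2(t+t^2)\,\C(|\nabla\gamma|^2).
\]
If $\gamma$ is harmonic, then $\eta_t=\gamma$.
\end{Lemma}

\begin{proof}
Given $S$ alone, $B^0_t$ is distributed as $Z_N$, where $(Z_k)$ is simple random walk and $N$ is an independent Poisson variable of mean $t$. By mass transport, the $\sigma$-finite measure $a(0)\Po$ is invariant for the chain $\tau_{Z_k}S$. Hence $\EE[a(0)|\nabla\gamma(Z_k,Z_{k+1})|^2]=2\C(|\nabla\gamma|^2)$ for every $k$. By Cauchy--Schwarz, the sum $A=\sum_{k<N}|\nabla\gamma(Z_k,Z_{k+1})|$ satisfies
\[
\EE[a(0)A^2]\le2\,\EE[N^2]\,\C(|\nabla\gamma|^2).
\]
This gives absolute convergence in \eqref{dual} and, by Jensen's inequality, the stated bound. Translation invariance follows from the covariance of $\nabla\gamma$. If $\gamma$ is harmonic then, given $(S,\T)$, its values along the backward walk form a martingale dominated by $|\gamma(0)|+A$. So $\eta_t(0)=\gamma(0)$.
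\end{proof}

The process \eqref{dual} is linear in $\gamma$ and adapted to the clocks. The height $\eta_t(s)$ changes only at the epochs of $\T_s$, where it jumps by $\Delta\eta_{t-}(s)/a(s)$. By Lemma \ref{apriori} and \eqref{parts}, the energy
\[
I(t)=\C(|\nabla\eta_t|^2)
\]
is bounded on bounded time intervals.

\section{The process converges to a harmonic surface}\label{converge}

Put $R(t)=\EE[a(0)^{-1}|\Delta\eta_t(0)|^2]$, so that $R\le2I$. The first identity below is the integrated form of the dissipation formula of \cite{FGG}, where more than four moments are assumed.

\begin{Lemma}\label{energy}
If $\nabla\gamma\in\Hs$, then $I(t)=I(0)-\int_0^tR(u)\,du$. If $\gamma=\phi\in\Ls$, then also
\[
I(t)\le\frac3{2t}\,\Eo[a(0)\phi(0)^2].
\]
\end{Lemma}

\begin{proof}
At an epoch of $\T_s$, the square of the gradient on the edge $(s,s')$ changes by
\[
j(s,s')=\Big(\frac{\Delta\eta(s)}{a(s)}\Big)^2-2\nabla\eta(s,s')\,\frac{\Delta\eta(s)}{a(s)},
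\]
evaluated just before the epoch. We have
\[
\sum_{s'\sim s}j(s,s')=-\frac{|\Delta\eta(s)|^2}{a(s)},\qquad \sum_{s'\sim s}|j(s,s')|\le3\sum_{s'\sim s}|\nabla\eta(s,s')|^2 .
\]
Since $I$ is locally bounded, the second bound justifies using the compensation formula for Poisson processes and then mass transport. They give
\[
I(t)-I(0)=\frac12\int_0^t\EE\sum_{s\sim0}\big[j_u(0,s)+j_u(s,0)\big]\,du=-\int_0^tR(u)\,du .
\]

If $\gamma=\phi\in\Ls$, then $\eta_t$ is translation invariant, and $N(t)=\EE[a(0)\eta_t(0)^2]$ is locally bounded by Lemma \ref{apriori}. At an epoch of $\T_0$ the quantity $a(0)\eta(0)^2$ changes by $2\eta(0)\Delta\eta(0)+|\Delta\eta(0)|^2/a(0)$. Compensation and \eqref{parts} give $N(t)-N(0)=\int_0^t(R-2I)$. Adding the two identities and using that $I$ is nonincreasing, we get
\[
2tI(t)\le2\int_0^tI(u)\,du\le N(0)+I(0)\le3N(0).\qedhere
\]
\end{proof}

\begin{proof}[{\bf Proof of (b) of Theorem \ref{main}}]
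Let $h=\Pi\gamma$. Given $\varepsilon>0$, choose $\phi\in\Ls$ with $\C(|\nabla(\gamma-h-\phi)|^2)\le\varepsilon^2$. The surface $h$ is fixed by the dynamics. Hence $\eta_t-h$ is the sum of the harness processes started from $\gamma-h-\phi$ and from $\phi$. By Lemma \ref{energy}, the energy of the first never exceeds $\varepsilon^2$, and the energy of the second tends to zero. This proves the convergence.

If $\gamma$ has tilt $c$, apply Proposition \ref{orth} to $\gamma-\gamma_c$ and any $J\in\Hd$. Its integrability conditions hold by \eqref{M} and Cauchy--Schwarz. We find that $\nabla(\gamma-\gamma_c)$ is orthogonal to $\Hd$, so $\Pi\gamma=h_c$.
\end{proof}

\section{Uniqueness of harmonic surfaces}\label{unique}

\begin{proof}[{\bf Proof of (c) of Theorem \ref{main}}]
We apply Proposition \ref{orth} with $J=\nabla g$ and $\eta=g-\gamma_c$. This is allowed because
\[
J\nabla\eta=|\nabla g|^2-\nabla g\,\nabla\gamma_c\ge-|c|\,\ell\,|\nabla g| .
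\]
We obtain $\C(|\nabla g|^2)=\C(\nabla g\,\nabla\gamma_c)<\infty$. Thus $\nabla g\in\Hd$, that is, $g-g(0)=\Pi g$. Since $g$ has tilt $c$, item (b) gives $\Pi g=h_c$. If $Dc=0$, then $h_c=0$ by \eqref{Dij}. In that case $g$ is constant, and its tilt $c$ must be zero.
\end{proof}

\section{The random walk and the environment process}\label{walk}

\parb{Networks}
A \emph{network} consists of a standard Borel space $\Omega$ with a finite measure $\mu$, a standard Borel space of directed edges, and a kernel $\kappa(x,de)$. Each edge $e$ has endpoints $e^-,e^+\in\Omega$ and a reversal $\bar e$. Reversal is an involution that exchanges the endpoints, and all these maps are measurable. The measure $\kappa(x,\cdot)$ is carried by $\{e^-=x\}$ and has finite mass $\kappa(x)$. We assume that
\[
m(de)=\int\mu(dx)\,\kappa(x,de)
\]
is invariant under reversal. The associated process $X_t$, when at $x$, takes the edge $e$ at rate $\kappa(x,de)$ and moves to $e^+$. We write $P_x,E_x$ for its law and expectation, and $P_t$ for its semigroup.

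A flux is now a function with $\zeta(\bar e)=-\zeta(e)$, and $W_t(\zeta)$ is the sum of $\zeta$ over the edges taken up to time $t$. For a function $\phi$ on $\Omega$ put $\phi_\pm(e)=\phi(e^\pm)$ and $\nabla\phi=\phi_+-\phi_-$. Also put
\[
\Div\zeta(x)=\int\kappa(x,de)\,\zeta(e),\qquad \Gamma\zeta(x)=\int\kappa(x,de)\,\zeta(e)^2 .
\]
The norm of $L^2(\mu)$ or $L^2(m)$ is denoted by $\|\cdot\|$, so $\|\zeta\|^2=\mu(\Gamma\zeta)$.

\begin{Theorem}[Maximal inequality]\label{max}
Suppose that, for $\mu$-almost every starting point, $X$ does not explode. For a flux $\zeta\in L^2(m)$ let
\[
\zeta^*(x)=\sup_{T\in\{1,2,4,\dots\}}E_x\Big[1\wedge\frac1T\sup_{t\le T}W_t(\zeta)^2\Big].
\]
There is a universal constant $C$ such that $\mu(\zeta^*>\delta)\le C\delta^{-2}\|\zeta\|^2$ for all $0<\delta\le1$.
\end{Theorem}

The proof uses three classical tools. Suppose for the moment that $\kappa$ is bounded. Then the generator $L=\Div\nabla$ is bounded and self-adjoint on $L^2(\mu)$, the process is stationary and reversible under $P_\mu$, and
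\begin{equation}\label{parts2}
\mu(\phi\Div\alpha)=-\tfrac12\,m(\alpha\nabla\phi)
\end{equation}
for $\phi\in L^2(\mu)$ and fluxes $\alpha\in L^2(m)$.

The first tool is the spectral bound of \cite{KV}. If $\nu_\alpha$ is the spectral measure of $\Div\alpha$ with respect to $-L$, then
\begin{equation}\label{spec}
\int z^{-1}\,\nu_\alpha(dz)\le\tfrac12\|\alpha\|^2 .
\end{equation}
Indeed, let $A=\int(\varepsilon+z)^{-1}\nu_\alpha(dz)$ and $\phi=(\varepsilon-L)^{-1}\Div\alpha$. Then $\|\nabla\phi\|^2\le2A$, and \eqref{parts2} gives $A\le\frac12\|\alpha\|\sqrt{2A}$. Now let $\varepsilon\to0$.

The second tool is the following inequality, for bounded $\phi$:
\begin{equation}\label{LZ}
E_\mu\sup_{t\le T}\phi(X_t)^2\le2\|\phi\|^2+18\,T\|\nabla\phi\|^2 .
\end{equation}
It comes from the decomposition of Lyons and Zheng \cite{LZ}. Let $M$ and $\hat M$ be the Dynkin martingales of $\phi$ for $X$ and for its time reversal on $[0,T]$. Outside the jump times, $2[\phi(X_t)-\phi(X_0)]=M_t-(\hat M_T-\hat M_{T-t})$. Both martingales have second moment $T\|\nabla\phi\|^2$ at time $T$, so Doob's inequality yields \eqref{LZ}.

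The third tool is Hopf's maximal ergodic inequality \cite{Kre}, applied to $P_1$. For $f\ge0$ and $\M f=\sup_{n\ge1}n^{-1}\int_0^nP_tf\,dt$, where $n$ runs over the integers,
\begin{equation}\label{hopf}
\mu(\M f>\delta)\le\mu(f)/\delta .
\end{equation}

The next lemma is the main step.

\begin{Lemma}\label{key}
Suppose that $\kappa$ is bounded and $\Gamma\zeta\le1$ everywhere. There is a function $G$ with $\|G\|^2\le C\|\zeta\|^2$, where $C$ is universal, such that for all $T\in\{1,2,4,\dots\}$ and almost every $x$,
\[
\frac1T\,E_x\sup_{t\le T}W_t(\zeta)^2\le8\,\M(\Gamma\zeta)(x)+G(x).
\]
\end{Lemma}

\begin{proof}
Put $\lambda=1/T$. The function $\Div\zeta$ is bounded, and hence so is
\[
\chi=\chi_T=\int_0^\infty e^{-\lambda t}P_t\Div\zeta\,dt=(\lambda-L)^{-1}\Div\zeta .
\]
The corrected flux $\xi=\zeta+\nabla\chi$ satisfies $\Div\xi=\lambda\chi$. Let $\varepsilon_T=\lambda\|\chi\|^2$.

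\emph{Summability.} For $z>0$, the sum of $\lambda(\lambda+z)^{-2}$ over dyadic $\lambda$ is at most $4/z$. By \eqref{spec},
\begin{equation}\label{summable}
\sum_T\varepsilon_T=\int\sum_\lambda\frac{\lambda}{(\lambda+z)^2}\,\nu_\zeta(dz)\le2\|\zeta\|^2 .
\end{equation}

\emph{A fourth moment estimate.} We test the equation $\Div\xi=\lambda\chi$ against $\chi^3$. We have $\nabla(\chi^3)=q\nabla\chi$, where $q=\chi_-^2+\chi_-\chi_++\chi_+^2$ satisfies
\[
\tfrac34(\chi_-+\chi_+)^2\le q\le\tfrac32(\chi_-^2+\chi_+^2).
\]
Since $\zeta=\xi-\nabla\chi$, we also have
\begin{equation}\label{polar}
2\,\xi\,\nabla\chi=\xi^2+(\nabla\chi)^2-\zeta^2 .
\end{equation}
By \eqref{parts2}, $\lambda\mu(\chi^4)=-\frac12m(q\,\xi\,\nabla\chi)$. Therefore
\[
4\lambda\,\mu(\chi^4)+m(q\,\xi^2)+m\big(q(\nabla\chi)^2\big)=m(q\,\zeta^2)\le3\,\mu(\chi^2\,\Gamma\zeta)\le3\|\chi\|^2 .
\]
The last inequality is where the hypothesis $\Gamma\zeta\le1$ is essential. Introducing the flux $F=(\chi_-+\chi_+)\,\xi$, we conclude that
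\begin{equation}\label{four}
\lambda\,\mu(\chi^4)\le\|\chi\|^2,\qquad \|F\|^2\le4\|\chi\|^2,\qquad \|\nabla(\chi^2)\|^2\le4\|\chi\|^2 .
\end{equation}

\emph{The variance of the corrected flux.} Since $\xi\,\nabla\chi=F-2\chi_-\,\xi$, we have
\[
\int\kappa(x,de)\,(\xi\,\nabla\chi)(e)=\Div F(x)-2\lambda\chi(x)^2 .
\]
Integrating \eqref{polar} against $\kappa(x,\cdot)$ and dropping two nonpositive terms gives the pointwise bound
\begin{equation}\label{compare}
\Gamma\xi\le\Gamma\zeta+2\Div F .
\end{equation}
Let $f_T=T^{-1}\int_0^TP_t\Div F\,dt$. We use $(1-e^{-y})^2\le y$, then \eqref{spec} and \eqref{four}, to get
\begin{equation}\label{fT}
\|f_T\|^2=\int\Big(\frac{1-e^{-Tz}}{Tz}\Big)^2\nu_F(dz)\le\frac\lambda2\,\|F\|^2\le2\varepsilon_T .
\end{equation}

\emph{The corrector along the path.} Let $g_T(x)=\lambda E_x\sup_{t\le T}\chi(X_t)^2$. By Jensen's inequality, \eqref{LZ} with $\phi=\chi^2$, and \eqref{four},
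\begin{equation}\label{gT}
\|g_T\|^2\le\lambda^2\big(2\mu(\chi^4)+18\,T\|\nabla(\chi^2)\|^2\big)\le74\,\varepsilon_T .
\end{equation}

\emph{Conclusion.} Under $P_x$, the process $M_t=W_t(\xi)-\lambda\int_0^t\chi(X_u)\,du$ is a square integrable martingale with bracket $\int_0^t\Gamma\xi(X_u)\,du$. Since $W_t(\zeta)=W_t(\xi)-\chi(X_t)+\chi(X_0)$ and $\lambda T=1$,
\[
\sup_{t\le T}|W_t(\zeta)|\le\sup_{t\le T}|M_t|+3\sup_{t\le T}|\chi(X_t)| .
\]
Doob's inequality and \eqref{compare} give
\[
\frac1T\,E_x\sup_{t\le T}W_t(\zeta)^2\le\frac8T\int_0^TP_t\Gamma\xi(x)\,dt+18\,g_T(x)\le8\,\M(\Gamma\zeta)(x)+16|f_T(x)|+18\,g_T(x).
\]
Take $G=\sup_T(16|f_T|+18g_T)$. By \eqref{fT}, \eqref{gT} and \eqref{summable}, $\|G\|^2\le C\sum_T\varepsilon_T\le2C\|\zeta\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{max}]
Suppose first that $\kappa$ is bounded. The edges with an endpoint in $\{\Gamma\zeta=\infty\}$ form an $m$-null set, which is never used from almost every starting point. Setting $\zeta=0$ on these edges, we may assume that $w=1+\Gamma\zeta$ is finite everywhere.

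Consider the network with $\kappa'(x,\cdot)=\kappa(x,\cdot)/w(x)$ and $\mu'=w\mu$, and mark its objects with a prime. It has the same edge measure $m$, the measure $\mu'$ is finite, and $\Gamma'\zeta=\Gamma\zeta/w\le1$. Its process is a time change of $X$, with $W_t(\zeta)=W'_{A_t}(\zeta)$ for $A_t=\int_0^tw(X_u)\,du$. By Markov's inequality,
\[
P_x(A_T>2T)=P_x\Big(\int_0^T\Gamma\zeta(X_u)\,du>T\Big)\le\M(\Gamma\zeta)(x).
\]
On the complementary event we apply Lemma \ref{key} to the new network at time $2T$. This gives
\[
\zeta^*\le\M(\Gamma\zeta)+16\,\M'(\Gamma'\zeta)+2G' .
\]
We have $\mu\le\mu'$, $\mu'(\Gamma'\zeta)=\|\zeta\|^2$ and $\mu'(G'^2)\le C\|\zeta\|^2$. The theorem follows in this case from \eqref{hopf} for the two networks and Chebyshev's inequality.

For unbounded $\kappa$, let $X^n$ be the process of the network in which only the edges with $\kappa(e^-),\kappa(e^+)\le n$ are kept. Couple it with $X$ so that the two agree until $X$ first takes a deleted edge. If $X$ does not explode, then for each $T$ they agree on $[0,T]$ for all large $n$. Hence $\zeta^*\le\liminf_n\zeta^*_n$ almost everywhere, where $\zeta_n^*$ is the maximal function for $X^n$. Fatou's lemma completes the proof.
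\end{proof}

The last coupling also shows that $\mu$ is stationary for a nonexplosive $X$.

\begin{Corollary}\label{negligible}
Suppose that $X$ does not explode and that $\zeta$ is a limit in $L^2(m)$ of gradients of bounded functions. Then, for $\mu$-almost every $x$,
\[
T^{-1/2}\sup_{t\le T}|W_t(\zeta)|\longrightarrow0\qquad\text{in $P_x$-probability}.
\]
\end{Corollary}

\begin{proof}
It suffices to consider dyadic $T$. If $\phi$ is bounded, so is $W_t(\nabla\phi)$, and thus
\[
\limsup_{T}E_x\Big[1\wedge\frac1T\sup_{t\le T}W_t(\zeta)^2\Big]\le2\,(\zeta-\nabla\phi)^*(x).
\]
By Theorem \ref{max}, the right side tends to zero in $\mu$-measure as $\nabla\phi\to\zeta$.
\end{proof}

The martingale part is standard. Call the network \emph{ergodic} if $\mu$ is a probability and every set $B$ with $m(e^-\in B,\,e^+\notin B)=0$ has measure $0$ or $1$. The stationary process is then ergodic.

\begin{Lemma}\label{mart}
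Let the network be ergodic and nonexplosive, and let $\zeta_1,\dots,\zeta_d\in L^2(m)$ be fluxes with zero divergence. For almost every $x$, under $P_x$, the process $(T^{-1/2}W_{Tt}(\zeta_i))_{i\le d}$ converges in law to a Brownian motion with covariance $m(\zeta_i\zeta_j)$.
\end{Lemma}

\begin{proof}
The $W(\zeta_i)$ are locally square integrable martingales. By Birkhoff's theorem, for each $f\in L^1(m)$ and almost every $x$,
\[
\frac1T\int_0^T\int\kappa(X_u,de)f(e)\,du\longrightarrow m(f)\qquad P_x\text{-almost surely}.
\]
Taking $f=\zeta_i\zeta_j$ gives the convergence of the brackets. Taking $f=\zeta_i^2\one\{|\zeta_i|>R\}$ and letting $R\to\infty$ gives the Lindeberg condition. These are the hypotheses of the martingale functional central limit theorem \cite[Theorem VIII.3.22]{JS}.
\end{proof}

\begin{proof}[{\bf Proof of (d) of Theorem \ref{main}}]
Let $\Omega$ be the space of configurations that contain the origin and have bounded cells, and let $\mu=\Po$. The edges are the pairs $(S,s)$ with $s\sim0$. Such an edge goes from $S$ to $\tau_sS$, has rate $1$, and has reversal $(\tau_sS,-s)$. By mass transport this is a network, with $m=2\C$. Its process is $X_t=\tau_{Y_t}S$, and $W_t(\nabla\eta)=\eta(Y_t)-\eta(0)$. If $m(e^-\in B,\,e^+\notin B)=0$, then by connectedness $\one_B(\tau_sS)$ almost surely does not depend on $s\in S$. Since $S$ is ergodic, so is the network.

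To rule out explosion, let $Y^n$ be the walk on the edges whose endpoints both have degree at most $n$. Apply Theorem \ref{max} to this truncated network and the flux $\nabla\gamma_{e_i}/R$. For dyadic $T$ and $\delta\in(0,1)$, the averaged probability that $\sup_{t\le T}|e_i\cdot Y^n_t|>R\sqrt T$ is at most $\delta+C\delta^{-2}R^{-2}\C(\ell^2)$, uniformly in $n$. The cube $[-R\sqrt T,R\sqrt T]^d$ contains finitely many points. So if $Y$ explodes before time $T$, it leaves the cube after finitely many jumps, and $Y^n$ follows the same path for all large $n$. Letting $R\to\infty$ and then $\delta\to0$ shows that this has probability zero.

Now $\nabla(\gamma_{e_i}-h_{e_i})\in\Hp$, so Corollary \ref{negligible} gives the statement about $H(Y_t)-Y_t$. Lemma \ref{mart} with $\zeta_i=\nabla h_{e_i}$ shows that the rescaled process $H(Y_t)$ converges to a Brownian motion with covariance $2D$. Together they prove (d).
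\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{rcm}}]
Use the network whose states are the environments and whose edges are the pairs $(\omega,x)$, with rate $\omega(0,x)$ and reversal $(\tau_x\omega,-x)$. Ergodicity and nonexplosion follow as in the previous proof. The flux $(\omega,x)\mapsto c\cdot x$ is in $L^2(m)$. As in Lemma \ref{decomp}, it is the sum of a limit of gradients of bounded functions and an orthogonal divergence-free flux $\zeta_c$. Corollary \ref{negligible} and Lemma \ref{mart} give the invariance principle, with variance $\|\zeta_c\|^2$ in direction $c$.

Suppose that each $1/\omega(0,e_i)$ is integrable. Put $J(\omega,\pm e_i)=\pm c_i/\omega(0,\pm e_i)$, and $J=0$ on the other edges. This is a divergence-free flux in $L^2(m)$, and its inner product with $c\cdot x$ is $2|c|^2$. Hence $\zeta_c\ne0$ for $c\neq0$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{kv}}]
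Take as edges the pairs $(x,y)$ of states, with $\kappa=Q$, and let $\phi_\lambda=(\lambda+1-Q)^{-1}V$. The hypothesis says that $\int(1-z)^{-1}\rho(dz)<\infty$. By the spectral theorem, as in \cite{KV}, $\nabla\phi_\lambda$ converges in $L^2(m)$ as $\lambda\to0$ to a flux $\zeta$ with
\[
\Div\zeta=-V,\qquad \|\zeta\|^2=2\int(1-z)^{-1}\rho(dz).
\]
Since $\nabla:L^2(\mu)\to L^2(m)$ is bounded, $\zeta$ is a limit of gradients of bounded functions. Write
\[
\sum_{k<n}V(Z_k)=\sum_{k<n}\big[\zeta(Z_k,Z_{k+1})+V(Z_k)\big]-\sum_{k<n}\zeta(Z_k,Z_{k+1}).
\]
The terms in square brackets are martingale differences with variance $\|\zeta\|^2-\|V\|^2=\sigma^2$ under $P_\mu$. By the argument of Lemma \ref{mart}, their sums satisfy the invariance principle from almost every starting point.

The process of the network is $X_t=Z_{N(t)}$, where $N$ is an independent Poisson process of rate $1$, and $N(2n)\ge n$ with probability tending to one. Corollary \ref{negligible} therefore shows that, for almost every $x$,
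\[
n^{-1/2}\max_{j\le n}\Big|\sum_{k<j}\zeta(Z_k,Z_{k+1})\Big|\longrightarrow0\qquad\text{in $P_x$-probability}.\qedhere
\]
\end{proof}

\section{Final comments}

\subsection{The matrix $D$ can be degenerate when $d\ge3$}\label{example}

Take a stationary renewal process on $\R$ whose gaps have a density, finite mean and infinite variance. For $x\in\R^d$, let $R(x)=R(x_1)$ be $1$ plus one tenth of the distance from $x_1$ to the renewal set. Then $R$ is stationary, ergodic and $\frac1{10}$-Lipschitz, and $\E[R(0)^{d-2}]=\infty$.

Say that $x$ and $y$ \emph{conflict} if $|x-y|\le R(x)\wedge R(y)$. Go through a sequence of independent Poisson processes of intensity $1$. From each one, accept the points that conflict neither with another point of the same process nor with a point accepted earlier. The set $S$ of accepted points is stationary and ergodic. The sites that conflict with no point of $S$ form an open set. This set is almost surely empty, because a fixed ball that is still available receives an accepted point in each round with probability bounded below. Hence $\operatorname{dist}(x,S)\le R(x)$ for all $x$.

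It follows that the balls of radius $R(s)/3$ around the points $s\in S$ are disjoint, and that $\Vor(s)$ lies within distance $\frac{10}9R(s)$ of $s$. So the edges at $s$ have length at most $\frac{20}9R(s)$, the function $R$ is comparable to $R(s)$ along them, and the degrees are bounded. The intensity is positive and finite, and can be normalized by a dilation. Spreading the contribution of each point over its ball gives $\C(\ell^2)\le C\,\E[R(0)^{2-d}]<\infty$. Thus \eqref{M} holds.

Let $z_n=\E[(R(0)\wedge n)^{d-2}]$, so that $z_n\to\infty$, and define
\[
\eta^n(s)=\frac1{z_n}\int_0^{s\cdot e_1}(R(t)\wedge n)^{d-2}\,dt .
\]
This surface has covariant gradient, and it has tilt $e_1$ by the ergodic theorem. As before,
\[
\C(|\nabla\eta^n|^2)\le\frac C{z_n^2}\,\E\big[R(0)^{2-d}(R(0)\wedge n)^{2d-4}\big]\le\frac C{z_n}.
\]
The proof of Proposition \ref{orth} applies to surfaces that depend on $R$ as well as on $S$. With $J=\nabla h_{e_1}$ and $\eta=\eta^n-\gamma_{e_1}$ it gives
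\[
D_{11}=\C(\nabla h_{e_1}\nabla\eta^n)\le(CD_{11}/z_n)^{1/2},
\]
and so $D_{11}=0$. By Theorem \ref{main}, the harness process started from the hyperplane $\gamma_{e_1}$ becomes flat, and no harmonic surface of finite energy has tilt $e_1$.

\subsection{Other graphs and other walks}

The geometry of the Delaunay graph was used only in the two criteria for $D$ to be positive definite, in the second half of Lemma \ref{lines}, and in the example above. The rest of Theorem \ref{main} holds for any connected, locally finite graph that is constructed from $S$ in a translation covariant way and satisfies \eqref{M}. If $\Eo a(0)<\infty$, we can also apply Section \ref{walk} with $\mu$ proportional to $a(0)\Po$. This gives the quenched invariance principle for the walk with total jump rate $1$, with covariance $2D/\Eo a(0)$.

\subsection{Stronger forms of convergence}

We have not proved that the gradients of the harness process converge almost surely, and we give no rate of convergence. Nor do we prove that the corrector is sublinear uniformly in large boxes, as it is under the hypotheses of \cite{Rou}. In view of \cite{BCKW}, we do not expect this last property to follow from \eqref{M} and \eqref{F} in high dimensions.

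\end{document}
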